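\documentclass{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Cons}{\mathrm{Cons}}
\newcommand{\Exp}{\mathrm{Exp}}
\newcommand{\Pol}{\mathrm{Poly}}
\newcommand{\Subexp}{\mathrm{SubExp}}
\newcommand{\Sub}{\mathrm{SubPoly}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\V}{\mathrm V}
\newcommand{\K}{\mathrm K}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\norml}{\trianglelefteq}
\renewcommand{\wr}{\mathbin{\mathrm{wr}}}

\begin{document}

\title[The graph-type of a transitive permutation group]{On the graph-type of a transitive permutation group}
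\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider the connected $G$-arc-transitive graphs with a given local group $L$. We show that the largest order of an arc-stabiliser grows exponentially with the number of vertices if some normal subgroup of $L$ is unfaithful on one of its orbits, more slowly than every power of the number of vertices if $L$ is semiprimitive, and polynomially in all other cases. This proves a conjecture of Mitrovi\'c and Verret, and solves a problem of Poto\v{c}nik, Spiga and Verret for every group that is not semiprimitive.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, graphs are finite, simple and connected, groups other than free groups are finite, and actions are on the right. Let $G\le\Aut(\Gamma)$ be transitive on the arcs of a graph $\Gamma$. The stabiliser $G_v$ of a vertex $v$ induces a transitive group $G_v^{\Gamma(v)}$ on the neighbourhood $\Gamma(v)$. When this group is permutation isomorphic to $L$, the pair $(\Gamma,G)$ is called \emph{locally-$L$}. We always assume that $L$ has degree at least $2$.

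Poto\v{c}nik, Spiga and Verret~\cite{PSV} asked how large the stabiliser $G_{uv}$ of an arc can be in terms of $L$ and $n=|\V(\Gamma)|$. They use five classes of functions:
\begin{itemize}
\item $\Cons$, the constant functions;
\item $\Sub$, the unbounded $f$ with $\log f(n)/\log n\to0$;
\item $\Pol$, the functions $n^\alpha$ with $\alpha>0$;
\item $\Subexp$, the $f$ with $\log f(n)/\log n$ unbounded and $\log f(n)/n\to0$;
\item $\Exp$, the functions $\alpha^n$ with $\alpha>1$.
\end{itemize}

\begin{definition}[\cite{PSV}]
Let $\cC$ be one of these classes. The group $L$ is \emph{$\cC$-graph-restrictive} if some $f\in\cC$ satisfies $|G_{uv}|\le f(n)$ for all locally-$L$ pairs. It is \emph{$\cC$-graph-unrestrictive} if some $f\in\cC$ satisfies $|G_{uv}|\ge f(n)$ for locally-$L$ pairs with $n$ arbitrarily large. If both hold, then $L$ has \emph{graph-type $\cC$}.
\end{definition}

Each $L$ has exactly one graph-type. Problem~3 of~\cite{PSV} is to find it, and Question~4 asks whether $\Sub$ or $\Subexp$ ever occurs.

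It is shown in~\cite{PSV} that every $L$ is $\Exp$-graph-restrictive and that imprimitive wreath products have graph-type $\Exp$. It is also shown there that a non-regular group with a system of two blocks is $\Pol$-graph-unrestrictive, and has graph-type $\Exp$ if a non-identity element fixes one of these blocks pointwise. Hujdurovi\'c, Poto\v{c}nik and Verret~\cite{HPV} proved that the three groups of degree $6$ left undecided in~\cite{PSV} have graph-type $\Exp$. Mitrovi\'c and Verret~\cite{MV} obtained graph-type $\Exp$ whenever a non-identity element of $L$ is supported on a single proper block. They conjectured~\cite[Conjecture~1.3]{MV} that $L$ has graph-type $\Exp$ if and only if the kernel of its action on some system of proper blocks is unfaithful on a block. In the other direction, Verret~\cite{Verret} gave a polynomial upper bound for a special class of groups, which includes the dihedral group of degree $6$.

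A transitive group is \emph{semiprimitive} if all its intransitive normal subgroups are semiregular. Groups of graph-type $\Cons$ are semiprimitive~\cite[Theorem~4]{PSVRes}. The converse is conjectured in~\cite{PSVRes}, and contains the conjectures of Weiss~\cite{Weiss} and Praeger~\cite{Praeger} on primitive and quasiprimitive local groups.

\begin{definition}
A transitive permutation group is \emph{orbit-faithful} if each of its normal subgroups acts faithfully on each of its own orbits.
\end{definition}

Semiprimitive groups are orbit-faithful. The orbits of a normal subgroup form a system of blocks, so $L$ satisfies the condition of Mitrovi\'c and Verret precisely when it is not orbit-faithful. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $L$ be a transitive permutation group.
\begin{itemize}
\item[(i)] $L$ has graph-type $\Exp$ if and only if it is not orbit-faithful.
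\item[(ii)] $L$ has graph-type $\Pol$ if and only if it is orbit-faithful and not semiprimitive.
\item[(iii)] $L$ has graph-type $\Cons$ or $\Sub$ if and only if it is semiprimitive.
\end{itemize}
In particular, no transitive permutation group has graph-type $\Subexp$.
\end{theorem}

Part (i) is the conjecture of Mitrovi\'c and Verret. Part (iii) gives $|G_v|\le n^{o(1)}$ for locally primitive graphs of fixed valency, a weak form of the Weiss Conjecture. We have not been able to separate the two possibilities in (iii). By the theorem, the non-existence of groups of graph-type $\Sub$ is equivalent to the conjecture of~\cite{PSVRes}, and this is the only part of Problem~3 and Question~4 of~\cite{PSV} that remains open.

The paper is arranged as follows. Section~\ref{sec:prelim} collects some estimates, and Section~\ref{sec:class2} finds a large characteristic subgroup of class at most two in a nilpotent group. In Section~\ref{sec:poly} we prove the polynomial upper bound for orbit-faithful groups, and in Section~\ref{sec:semi} the subpolynomial upper bound for semiprimitive groups. Both bounds depend on the classification of finite simple groups. Sections~\ref{sec:exp} and~\ref{sec:lower} contain the exponential and the polynomial constructions, which do not. In Section~\ref{sec:end} we deduce Theorem~\ref{thm:main} and give some examples.

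\section{Preliminaries}\label{sec:prelim}

Let $(\Gamma,G)$ be a locally-$L$ pair of valency $d$ and order $n$, and let $(u,v)$ be an arc. For $N\le G$, we write $N_v^{[1]}$ for the kernel of $N_v$ on $\Gamma(v)$. Let $\pi$ be the set of primes not exceeding $d$. Three standard consequences of connectivity will be used freely.
\begin{itemize}
\item $G_v$ is a $\pi$-group.
\item If $N\norml G$ and $N_v^{\Gamma(v)}$ is semiregular, then $N_{uv}=1$.
\item If $U\le G$ and both $U_u^{\Gamma(u)}$ and $U_v^{\Gamma(v)}$ are transitive, then $U$ is edge-transitive.
\end{itemize}

We write $F(X)$, $E(X)$ and $F^*(X)=F(X)E(X)$ for the Fitting subgroup, the layer and the generalised Fitting subgroup of a group $X$. Recall that $C_X(F^*(X))\le F(X)$; see~\cite[Chapter~9]{Isaacs}. The orders of the simple groups and of their outer automorphism groups can be found in~\cite[Chapter~5]{KL}. In particular, $|\Out(T)|=|T|^{o(1)}$ for non-abelian simple $T$.

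We also use the theorem of Babai, Cameron and P\'alfy~\cite{BCP}: a primitive group of degree $m$ whose non-abelian composition factors have order at most $b$ has order at most $m^{c}$, where $c$ depends only on $b$.

\begin{lemma}\label{lem:pi}
For every finite set of primes $\pi$ there is a constant $c$ with the following properties.
\begin{itemize}
\item[(a)] Every non-abelian simple group $T$ satisfies $|T|\le c\,|T|_{\pi'}^3$. In particular, non-abelian simple $\pi$-groups have order at most $c$.
\item[(b)] Every $\pi$-subgroup of $\Sym(m)$ has order at most $c^m$.
\item[(c)] If $V$ is a finite vector space of characteristic $p$, and the non-abelian composition factors of $H\le\GL(V)$ are $\pi$-groups, then $|H:O_p(H)|\le|V|^c$.
\item[(d)] If $W$ is a direct product of non-abelian simple groups, then every $\pi$-subgroup of $\Aut(W)$ has order at most $|W|^c$.
\end{itemize}
\end{lemma}

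\begin{proof}
Since $(m!)_p\le p^{m/(p-1)}\le2^m$ for every prime $p$, we obtain (b), and also (a) for alternating groups.

Let $T$ be of Lie type, of untwisted rank $\ell$, over a field of order $q=p^f$. The order formulae show that $|T|^{1/3}\le|T|_p\le|T|^{1/2}$ and $|T|\ge q^{\ell^2/2}$. They also show that $|T|_{p'}$ divides a product of at most $\ell$ numbers $q^a-1$ with $a\le30\ell$. If $p\notin\pi$, then $|T|\le|T|_{\pi'}^3$. Suppose that $p\in\pi$. By lifting the exponent, there is $c_1=c_1(\pi)$ such that $(p^e-1)_r\le c_1e$ for all $e\ge1$ and $r\in\pi$. Hence the $(\pi\setminus\{p\})$-part of $|T|$ is at most $(30c_1f\ell)^{\ell|\pi|}$, which is $|T|^{o(1)}$ as $|T|\to\infty$. Thus $|T|_{\pi'}\ge|T|^{1/2-o(1)}$, and (a) follows.

For (c), let $H_i$ be the group induced by $H$ on a composition factor $V_i$ of the $\FF_pH$-module $V$. The affine group $V_i\rtimes H_i$ is primitive of degree $|V_i|$, so $|H_i|\le|V_i|^c$ by (a) and~\cite{BCP}. The kernel of $H\to\prod_iH_i$ is a normal $p$-subgroup, and (c) follows.

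Finally, a simple group $T$ is $2$-generated, so $|\Aut(T)|\le|T|^2$. Together with (b), applied to the action on the simple factors of $W$, this gives (d).
\end{proof}

\section{Characteristic subgroups of class two}\label{sec:class2}

In this section we prove a result on abstract groups which is needed in Section~\ref{sec:poly}.

\begin{theorem}\label{thm:class2}
Every nilpotent group $M$ has a characteristic subgroup of class at most $2$ and index at most $|M'|^9$.
\end{theorem}

The theorem is immediate from the next two lemmas. The first is an argument of Thompson~\cite{Thompson}, carried out among normal subgroups.

\begin{lemma}\label{lem:thompson}
Every nilpotent group $M$ has a normal subgroup of class at most $2$ and index at most $|M'|$.
\end{lemma}

\begin{proof}
Choose $H\norml M$ of least order subject to $|H:H'|\ge|M:M'|$. Then $|M:H|\le|M'|$. Suppose that $U=[H',H]$ is non-trivial, and let $U/U_0$ be a chief factor of $M$. This factor is central and of prime order, so commutation defines a non-trivial bimultiplicative map $H'\times H\to U/U_0$. Let $Y\le H'$ and $R\le H$ be its two kernels. Then $R\norml M$ and $|H:R|=|H':Y|>1$.

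Since $[H,R,R]$ and $[R,H,R]$ lie in $[H',R]\le U_0$, the three subgroups lemma gives $[R',H]\le U_0$. That is, $R'\le Y$. Hence $|R:R'|\ge|R|/|Y|=|H:H'|$, contrary to the choice of $H$.
\end{proof}

A characteristic subgroup as in the next lemma, of index bounded by some function of $|M:H|$, is provided by the theorem of Khukhro and Makarenko~\cite{KM}. We need a polynomial bound. The idea of the proof, that a strictly convex function on filtrations has a unique and hence invariant minimum, is taken from Kempf~\cite{Kempf}; see also~\cite{Derksen} for its use with tensors.

\begin{lemma}\label{lem:kempf}
If a group $M$ has a normal subgroup $H$ of class at most $2$, then it has a characteristic subgroup of class at most $2$ and index at most $|M:H|^9$.
\end{lemma}

\begin{proof}
By a \emph{filtration} we mean an increasing, right-continuous family $F=(F_t)_{0\le t\le1}$ of normal subgroups of $M$ with $F_1=M$. Call $F$ \emph{admissible} if $[F_x,F_y,F_z]=1$ whenever $x+y+z<1$, and put
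$$e(F)=\int_0^12t\log|M:F_t|\,dt.$$
Taking $F_t=H$ for all $t<1$ gives an admissible filtration with $e(F)=\log|M:H|$.

Every filtration is described by a chief series $1=A_0<\dots<A_r=M$ and weights $0\le a_1\le\dots\le a_r\le1$, with $F_t$ the product of those $A_i$ for which $a_i\le t$. It is admissible if and only if $a_i+a_j+a_k\ge1$ whenever $[A_i,A_j,A_k]\ne1$, and $e(F)=\sum_ia_i^2\log|A_i:A_{i-1}|$. By compactness, $e$ attains a minimum on the admissible filtrations. We claim that it does so only once.

Let $F$ and $F'$ be minimisers, described by $(A_i,a_i)_{i\le r}$ and $(B_j,b_j)_{j\le s}$. Put $C_{ij}=A_i\cap B_j$ and, for $i,j\ge1$,
$$m_{ij}=\log|C_{ij}:C_{i-1,j}C_{i,j-1}|\ge0.$$
For a subset $D$ of $\{1,\dots,r\}\times\{1,\dots,s\}$ which is closed downwards in the product order, let $C_D=\prod_{(i,j)\in D}C_{ij}$. Then
\begin{equation}\label{eq:mass}
\log|C_D|=\sum_{(i,j)\in D}m_{ij}.
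\end{equation}
Indeed, let $(i,j)$ be maximal in $D$ and let $D^-=D\setminus\{(i,j)\}$. We have $C_{i-1,j}C_{i,j-1}\le C_{D^-}\le A_{i-1}B_{j-1}$, while $C_{ij}\cap A_{i-1}B_{j-1}=C_{i-1,j}C_{i,j-1}$ by the modular law. So $\log|C_D:C_{D^-}|=m_{ij}$, and \eqref{eq:mass} follows by induction.

Define $F''_t$ to be the product of the $C_{ij}$ with $(a_i+b_j)/2\le t$. If three of the numbers $(a_i+b_j)/2$ have sum less than $1$, then so do the three $a_i$ or the three $b_j$, and the corresponding three groups $C_{ij}$ have trivial commutator. Commutators distribute over products of normal subgroups, so $F''$ is admissible. By \eqref{eq:mass},
$$e(F'')=\sum_{i,j}m_{ij}\Bigl(\frac{a_i+b_j}2\Bigr)^2=\frac{e(F)+e(F')}2-\frac14\sum_{i,j}m_{ij}(a_i-b_j)^2.$$
Minimality forces $a_i=b_j$ whenever $m_{ij}>0$. Fix $t$, and let $D=\{(i,j)\mid a_i\le t\}$ and $D'=\{(i,j)\mid b_j\le t\}$. By \eqref{eq:mass}, the group $C_{D\cap D'}$ has the same order as its overgroups $C_D=F_t$ and $C_{D'}=F'_t$. Thus $F=F'$, as claimed.

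By uniqueness, every term of the minimiser $F$ is characteristic in $M$. The group $K=\bigcup_{t<1/3}F_t$ has class at most $2$ by admissibility, and
$\frac19\log|M:K|\le e(F)\le\log|M:H|$.
\end{proof}

\section{A polynomial upper bound for orbit-faithful groups}\label{sec:poly}

\begin{theorem}\label{thm:poly}
Every orbit-faithful group is $\Pol$-graph-restrictive.
\end{theorem}

Throughout this section, $L$ is orbit-faithful and $(\Gamma,G)$ is a locally-$L$ pair, with the notation of Section~\ref{sec:prelim}. We call a quantity \emph{polynomially bounded} if it is at most $n^c$ for some $c$ depending only on $L$. Note that abelian normal subgroups of $L$ are semiregular.

\begin{lemma}\label{lem:subnormal}
If $S\norml N\norml G$ and $S\le G_{uv}$, then $S=1$.
\end{lemma}

\begin{proof}
Suppose that $S$ fixes an arc $(x,y)$. Then $S^{\Gamma(x)}$ is normal in $N_x^{\Gamma(x)}$ and fixes $y$, so it acts trivially on an orbit of $N_x^{\Gamma(x)}$. The latter group is normal in $G_x^{\Gamma(x)}$, and so $S^{\Gamma(x)}=1$. Thus $S$ fixes every arc $(z,x)$, and connectivity gives $S=1$.
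\end{proof}

\begin{lemma}\label{lem:metabelian}
If $M\norml G$ is metabelian, then $|M|$ is polynomially bounded.
\end{lemma}

\begin{proof}
As $M'$ is abelian, Lemma~\ref{lem:subnormal} shows that $M'$ contains no non-identity element fixing an arc. Hence, for every vertex $x$,
\begin{equation}\label{eq:central}
[M_x^{[1]},M_x]\le M'\cap M_x^{[1]}=1.
\end{equation}
List the vertices as $v=x_1,\dots,x_n$, so that each one after the first is adjacent to an earlier one. Put $A_i=\bigcap_{j\le i}M_{x_j}^{[1]}$ and $C_i=C_M(A_i)$. Then $A_n=1$ and $C_1\le\dots\le C_n$. By \eqref{eq:central}, $M_{x_i}\le C_i$.

Let $i<n$ and $y=x_{i+1}$. The group $A_i$ fixes $y$ and a neighbour of $y$, and $A_{i+1}$ is its kernel on $\Gamma(y)$. In particular, $|A_i:A_{i+1}|\le|L|$. Suppose that $A_{i+1}\ne A_i$. The centre of $M_y^{\Gamma(y)}$ is an abelian normal subgroup of $G_y^{\Gamma(y)}$, hence is semiregular, and so it does not contain $A_i^{\Gamma(y)}$. Therefore $M_y\not\le C_i$, and $C_i<C_{i+1}$.

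Since $|M:C_1|\le|M:M_v|\le n$, this happens for at most $\log_2n$ values of $i$. It follows that $|M|\le n|L||A_1|\le n|L|^{1+\log_2n}$.
\end{proof}

\begin{lemma}\label{lem:nilpotent}
If $M\norml G$ is nilpotent, then $|M|$ is polynomially bounded.
\end{lemma}

\begin{proof}
We use induction on $|M_v^{\Gamma(v)}|$. There are at most $|L|$ steps, so the exponent obtained depends only on $L$. The subgroup generated by all the vertex-stabilisers in $M$ is normal in $G$, has index at most $n$ in $M$, and has the same vertex-stabilisers as $M$. So we may assume that $M$ is generated by its vertex-stabilisers, and that $M\ne1$.

Suppose that $(M')_v^{\Gamma(v)}=M_v^{\Gamma(v)}$. Then $M_x=(M')_xM_x^{[1]}\le M'M_y$ for every arc $(x,y)$. By connectivity, $M'M_x$ does not depend on $x$, so it equals $M$. Since $M'\le\Phi(M)$, we get $M_x=M$ for all $x$, a contradiction.

Hence $(M')_v^{\Gamma(v)}<M_v^{\Gamma(v)}$, and $|M'|$ is polynomially bounded by induction. By Theorem~\ref{thm:class2}, $M$ has a characteristic metabelian subgroup of index at most $|M'|^9$. This subgroup is normal in $G$, and Lemma~\ref{lem:metabelian} completes the proof.
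\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
Let $O$ be the largest normal $\pi$-subgroup of $G$. We bound $|F^*(O)|$, $|O|$ and $|G_vO/O|$ in turn.

\smallskip\noindent\emph{Step 1: $|F^*(O)|$ is polynomially bounded.}
Lemma~\ref{lem:nilpotent} applies to $F(O)$. Let $E=E(O)$. As $Z(E)\le F(O)$, it remains to bound the order of $W=E/Z(E)=T_1\times\dots\times T_r$. By Lemma~\ref{lem:pi}(a), the simple groups $T_i$ have order at most $c$.

Let $S$ be the image of $E_{uv}$ in $W$, so that $|W:S|\le dn$. No $T_i$ lies in $S$. Otherwise the corresponding component, being perfect, would lie in $(E_{uv}Z(E))'\le E_{uv}$, contrary to Lemma~\ref{lem:subnormal}.

Write $T_I=\prod_{i\in I}T_i$, choose $I$ minimal with $ST_I=W$, and let $J$ be the complement of $I$. Adjoining the factors of $T_I$ to $S$ one at a time gives a strictly increasing chain, so $2^{|I|}\le dn$. The group $S$ projects onto $T_J$. Hence $S\cap T_J$ is normal in $T_J$, and is therefore trivial. Thus $S$ embeds in $T_I$, and $|W|\le|S||T_I|\le c^{2|I|}$ is polynomially bounded.

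\smallskip\noindent\emph{Step 2: $|O|$ is polynomially bounded.}
Take a chief series of $O$ through $F^*(O)$, and let $D$ be the intersection of the centralisers in $O$ of the factors below $F^*(O)$. Lemma~\ref{lem:pi}(c) and (d), applied to each of these factors, give $|O:D|\le|F^*(O)|^c$. Since $D$ stabilises a normal series of $F^*(O)$, the group $D/C_D(F^*(O))$ is nilpotent. Moreover, $C_D(F^*(O))$ lies in $D\cap F^*(O)$, which lies in the hypercentre of $D$. So $D$ is nilpotent, $D\le F(O)$, and $|O|\le|F^*(O)|^{c+1}$.

\smallskip\noindent\emph{Step 3: the order of $H=G_vO/O$ is polynomially bounded.}
Let $X=G/O$. Since $H$ is a $\pi$-subgroup of index at most $n$, we have $|X|_{\pi'}\le n$. Also, $X$ has no non-trivial normal $\pi$-subgroup. Therefore $F=F(X)$ is a $\pi'$-group, and no simple factor $T$ of $W=E(X)/Z(E(X))$ is a $\pi$-group. For each such $T$ we have $|T|_{\pi'}\ge2$, so $|T|\le|T|_{\pi'}^{3+\log_2c}$ by Lemma~\ref{lem:pi}(a). Hence $|F|$ and $|W|$ are polynomially bounded.

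Since $C_X(F^*(X))\le F$, the group $H$ acts faithfully on $F^*(X)$. An automorphism of $F$ of coprime order that is trivial on $F/\Phi(F)$ is trivial, and so is an automorphism of $E(X)$ that is trivial on $W$. Thus $H$ acts faithfully on $F/\Phi(F)\times W$. Now apply Lemma~\ref{lem:pi}(c) to the Sylow subgroups of $F/\Phi(F)$, whose characteristics lie outside $\pi$, and Lemma~\ref{lem:pi}(d) to $W$. This gives $|H|\le(|F||W|)^c$.

\smallskip
As $|G_{uv}|\le|O||H|$, the theorem follows.
\end{proof}

\section{Semiprimitive groups}\label{sec:semi}

\begin{theorem}\label{thm:semi}
Let $L$ be semiprimitive and let $\varepsilon>0$. There is a constant $C$ such that $|G_{uv}|\le C|\V(\Gamma)|^\varepsilon$ for every locally-$L$ pair $(\Gamma,G)$.
\end{theorem}

We reduce to simple groups along the lines of Praeger, Spiga and Verret~\cite{PrSV}, and treat groups of bounded rank by the product theorem, following Praeger, Pyber, Spiga and Szab\'o~\cite{PPSS}. For classical groups of large rank we use the next lemma. Its proof is a measuring argument in the style of Chermak and Delgado~\cite{CD}, with a varying parameter as in the Harder--Narasimhan filtration.

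\begin{lemma}\label{lem:slope}
Let $V$ be a vector space of dimension $m$ over a finite field of characteristic $p$. Let $P_1$ and $P_2$ be $p$-subgroups of $\GL(V)$ whose normalisers together generate an irreducible group. If $P_1\cap P_2$ has index at most $k$ in both $P_1$ and $P_2$, then $|P_1|\le k^{2m}$.
\end{lemma}

\begin{proof}
For $X\le\GL(V)$ and a subspace $W$, let $X[W]$ be the subgroup $\{g\in X\mid [V,g]\le W\}$. For $\lambda>0$, put
$$\varphi_{X,\lambda}(W)=\log|X[W]|-\lambda\dim W.$$
Let $D\le X$ and let $U,W$ be subspaces. Since $D[U]X[W]\subseteq X[U+W]$ and $D[U]\cap X[W]=D[U\cap W]$, we have
$$\varphi_{X,\lambda}(U+W)+\varphi_{D,\lambda}(U\cap W)\ge\varphi_{X,\lambda}(W)+\varphi_{D,\lambda}(U).$$
So if $U$ maximises $\varphi_{D,\lambda}$ and $W$ maximises $\varphi_{X,\lambda}$, then $U+W$ maximises $\varphi_{X,\lambda}$. Taking $D=X$, we see that $\varphi_{X,\lambda}$ has a unique largest maximiser $W_\lambda(X)$, which is invariant under the normaliser of $X$. For general $D\le X$ we obtain $W_\lambda(D)\le W_\lambda(X)$.

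The maximum of $\varphi_{X,\lambda}$ is a continuous, piecewise linear function of $\lambda$. It tends to $\log|X|$ as $\lambda\to0$, vanishes for large $\lambda$, and has derivative $-\dim W_\lambda(X)$ at all but finitely many points. Hence
\begin{equation}\label{eq:integral}
\int_0^\infty\dim W_\lambda(X)\,d\lambda=\log|X|.
\end{equation}

Let $D=P_1\cap P_2$. By \eqref{eq:integral}, the set of $\lambda$ with $W_\lambda(D)\ne W_\lambda(P_i)$ has measure at most $\log k$. So, for $\lambda$ outside a set of measure at most $2\log k$, we have $W_\lambda(P_1)=W_\lambda(P_2)$. This subspace is invariant under both normalisers, and so is $0$ or $V$. It is not $V$, because the proper subspace $[V,P_1]$ gives a larger value of $\varphi_{P_1,\lambda}$ than $V$ does. Now \eqref{eq:integral} yields $\log|P_1|\le2m\log k$.
\end{proof}

\begin{proposition}\label{prop:simple}
Let $d\ge2$, let $\pi$ be a finite set of primes and let $\delta>0$. Let $T$ be a non-abelian simple group generated by $\pi$-subgroups $A$ and $B$, with $A\cap B$ of index at most $d$ in each. If $|T|$ is large enough in terms of $d$, $\pi$ and $\delta$, then $|A|\le|T|^\delta$.
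\end{proposition}

\begin{proof}
For alternating groups this follows from Lemma~\ref{lem:pi}(b).

Suppose that $T$ is classical, with natural module $V$ of large dimension $m$ and characteristic $p$. Then $|T|\ge|V|^{m/3}$, and $T$ is the quotient of an irreducible group $\hat T\le\GL(V)$ by its scalars. Let $\hat A$ and $\hat B$ be the preimages of $A$ and $B$, and put $P_1=O_p(\hat A)$ and $P_2=O_p(\hat B)$. The core $C_0$ of $\hat A\cap\hat B$ in $\hat B$ has index at most $k=d\cdot d!$ in $\hat A$, and $P_1\cap C_0\le O_p(C_0)\le P_2$. Hence $|P_1:P_1\cap P_2|\le k$, and symmetrically $|P_2:P_1\cap P_2|\le k$. Lemmas~\ref{lem:pi}(c) and~\ref{lem:slope} give $|A|\le|V|^ck^{2m}$. This is at most $|T|^\delta$ once $m$ exceeds a bound depending on $d$, $\pi$ and $\delta$.

It remains to consider groups of Lie type of bounded rank. By the product theorem~\cite{BGT,PS}, there is $\eta>0$, depending only on the rank, such that every generating set $S$ of $T$ satisfies $S^3=T$ or $|S^3|\ge|S|^{1+\eta}$. Take $S=A\cup B$ and put $C=A\cap B$. The set $ABA$ is a union of at most $d$ double cosets $AbA$ with $b\in B$, and
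$$|AbA|/|A|=|A:A\cap A^b|\le|A:C\cap C^b|\le d^2.$$
So $|ABA|\le d^3|A|$, and likewise $|BAB|\le d^3|B|$. As $S^3\subseteq ABA\cup BAB$, we get $|S^3|\le2d^3|S|$. Thus either $|S|^\eta\le2d^3$, or $|T|\le2d^3(|A|+|B|)\le4d^3|T|_\pi$. In the second case $|T|$ is bounded by Lemma~\ref{lem:pi}(a). In both cases $|A|$ is bounded, which suffices.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:semi}]
Choose $N\norml G$ maximal subject to $N_v^{\Gamma(v)}$ being intransitive. Since $L$ is semiprimitive, $N_{uv}=1$. We use bars for images in $G/N$, so that $\overline{G_{uv}}\cong G_{uv}$. Let $\cA$ be the set of $N$-orbits on arcs; note that $|\cA|\le dn$. The kernel of $G$ on $\cA$ contains $N$, and its stabiliser of $v$ has the same orbits on $\Gamma(v)$ as $N_v$. By maximality this kernel is $N$. Thus $\overline G$ acts faithfully on $\cA$, with point-stabiliser $\overline{G_{uv}}$.

A normal subgroup of $G$ properly containing $N$ is edge-transitive, so each of its orbits on $\cA$ contains $(u,v)^N$ or $(v,u)^N$. Both of these points are fixed by $\overline{G_{uv}}$. Consequently:
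\begin{itemize}
\item[($*$)] no non-identity element of $\overline{G_{uv}}$ centralises a non-trivial normal subgroup of $\overline G$.
\end{itemize}

Let $\overline M=M/N$ be a minimal normal subgroup of $\overline G$. The group $\la M_u,M_v\ra$ is edge-transitive, so it contains every vertex-stabiliser of $M$ and is normal in $G$. It does not lie in $N$, and hence $\overline M=\la\overline{M_u},\overline{M_v}\ra$.

Suppose first that $C_{\overline G}(\overline M)\ne1$. Applying ($*$) to this normal subgroup gives $M_{uv}=1$. Then $[G_x^{[1]},M_x]\le G_x^{[1]}\cap M=1$ for $x\in\{u,v\}$. So the image of $G_u^{[1]}\cap G_v^{[1]}$ centralises $\overline M$, and is trivial by ($*$). Thus $|G_{uv}|\le|L|^2$.

We may now assume that $\overline M=T^r$, with $T$ non-abelian simple, and that $\overline G\le\Aut(T)\wr\Sym(r)$. Choose $0<\delta<1$ with $2\delta/(1-\delta)\le\varepsilon$. Choose $t$, depending only on $d$ and $\delta$, such that if $|T|>t$ then Proposition~\ref{prop:simple} applies and $c|\Out(T)|\le|T|^\delta$, with $c$ as in Lemma~\ref{lem:pi}.

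Suppose that $|T|\le t$. We can choose at most $d$ elements from each of $M_u$ and $M_v$ so that together they generate an edge-transitive group $U$. A free group of rank $2d$ has at most $t^{2d}$ homomorphisms to $T$, so the subgroup $\overline U$ of $T^r$ has order at most $t^{t^{2d}}$. Hence $|\cA|\le2|\overline U|$ is bounded, and so is $|G_{uv}|\le|\cA|!$.

Suppose finally that $|T|>t$. The projections of $\overline{M_u}$ and $\overline{M_v}$ to any simple factor of $\overline M$ satisfy the hypotheses of Proposition~\ref{prop:simple}. Therefore $|\overline{M_{uv}}|\le|\overline M|^\delta$. Since $|\overline M:\overline{M_{uv}}|\le|\cA|$, this gives $|\overline M|^{1-\delta}\le dn$. Now $\overline{G_{uv}}/\overline{M_{uv}}$ is a $\pi$-subgroup of $\Out(T)\wr\Sym(r)$, so by Lemma~\ref{lem:pi}(b),
$$|G_{uv}|\le|\overline{M_{uv}}|\,(c|\Out(T)|)^r\le|\overline M|^{2\delta}\le(dn)^\varepsilon.\qedhere$$
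\end{proof}

\section{Groups that are not orbit-faithful}\label{sec:exp}

\begin{theorem}\label{thm:exp}
A transitive group that is not orbit-faithful is $\Exp$-graph-unrestrictive.
\end{theorem}

As in~\cite{PSV,MV}, our graphs are lexicographic products of covers of a complete bipartite graph with an edgeless graph. Homological covers are used there. We need covers in which the preimage of a vertex-deleted subgraph falls into pieces of bounded size, and we obtain them from quotients of the affine symmetric group. For voltage assignments and lifts, see~\cite{MMP}.

\begin{lemma}\label{lem:cover}
Let $k\ge2$, and let $\Sigma=\K_{k,k}$ have vertices $(i,\epsilon)$ with $1\le i\le k$ and $\epsilon\in\{0,1\}$, where $\epsilon$ indicates the part. There are a constant $b$ and regular covering projections $\tilde\Sigma\to\Sigma$ of arbitrarily large degree such that
\begin{itemize}
\item[(a)] every automorphism of $\Sigma$ lifts to $\tilde\Sigma$;
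\item[(b)] every component of the preimage of $\Sigma-(1,0)$ covers $\Sigma-(1,0)$ with degree at most $b$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix $j\ge2$. For $1\le i\le k$, let $s_i$ be the involution of $\ZZ_{jk}$ that interchanges $z$ and $z+1$ for every $z\equiv i\pmod k$. The product $s_1s_2\cdots s_k$ sends $z$ to $z+k$ whenever $z\equiv1\pmod k$, so its order is at least $j$. On the other hand, the $s_h$ with $h\ne i$ commute with translation by $k$ and preserve $\{i+1,\dots,i+k\}$. They therefore generate a group of order at most $k!$.

Let $\zeta$ assign the voltage $s_i$ to the two arcs between $(i,0)$ and $(i,1)$, and the trivial voltage to all other arcs. Assign to each arc $e$ the tuple $\zeta^*(e)=(\zeta(e^a))_{a\in\Aut(\Sigma)}$, and let $\tilde\Sigma$ be a component of the cover derived from $\zeta^*$. The set of closed walks with trivial $\zeta^*$-voltage is invariant under $\Aut(\Sigma)$, which gives (a). The cycle $(1,0),(1,1),(2,0),(2,1),\dots,(k,0),(k,1)$ has $\zeta$-voltage $s_1\cdots s_k$, so the covering has degree at least $j$.

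Each image of $\Sigma-(1,0)$ under $\Aut(\Sigma)$ misses one of the edges $\{(i,0),(i,1)\}$. Hence the $\zeta^*$-voltages in $\Sigma-(1,0)$ generate a group of order at most $b=(k!)^{|\Aut(\Sigma)|}$. This gives (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exp}]
Let $L$ act on $\Omega$, with $|\Omega|=d$. There are a normal subgroup $K$ of $L$, with orbits $\Omega_1,\dots,\Omega_k$, and a non-identity element $s\in K$ that fixes $\Omega_1$ pointwise. Clearly $k\ge2$. Take a covering $\tilde\Sigma\to\Sigma$ as in Lemma~\ref{lem:cover}, of degree $D$ say, and write $(i(\sigma),\epsilon(\sigma))$ for the image of a vertex $\sigma$.

Let $\Gamma$ have as vertices the pairs $(x,\sigma)$ with $\sigma\in\V(\tilde\Sigma)$ and $x\in\Omega_{i(\sigma)}$, with $(x,\sigma)$ adjacent to $(y,\tau)$ whenever $\sigma$ is adjacent to $\tau$. This graph is connected and has $n=2dD$ vertices. The first coordinate identifies each neighbourhood with $\Omega$. Thus an automorphism $g$ of $\Gamma$ induces, at each vertex $v$, a permutation of $\Omega$, namely the map $\Gamma(v)\to\Gamma(v^g)$. Let $G$ be the group of automorphisms for which all these permutations lie in $L$.

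We show that $(\Gamma,G)$ is locally-$L$. The group $L$ permutes the orbits of $K$, so a pair $(l_0,l_1)\in L\times L$ acts on $\Sigma$ by $(i,\epsilon)\mapsto(i^{l_\epsilon},\epsilon)$. For every lift $a$ of this automorphism, the map
$$(x,\sigma)\mapsto(x^{l_{\epsilon(\sigma)}},\sigma^a)$$
belongs to $G$. So does $(x,\sigma)\mapsto(x,\sigma^a)$, for every lift $a$ of $(i,\epsilon)\mapsto(i,1-\epsilon)$. As the covering is regular, these maps generate a group that is transitive on second coordinates. Taking $l_0=l_1\in K$ and $a=1$, we conclude that $G$ is vertex-transitive. If $\epsilon(\sigma)=0$ and $l\in L$, then $(1,l)$ has a lift fixing $\sigma$. The resulting element of $G$ fixes $(x,\sigma)$ and induces $l$ on its neighbourhood. So the local group is $L$.

For each component $Y$ of the preimage of $\Sigma-(1,0)$, define an automorphism $s_Y$ of $\Gamma$ by
$$(x,\sigma)^{s_Y}=\begin{cases}(x^s,\sigma)&\text{if $\sigma\in Y$ and $\epsilon(\sigma)=0$,}\\(x,\sigma)&\text{otherwise.}\end{cases}$$
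Consider a vertex $(y,\tau)$. If $\epsilon(\tau)=0$, then $s_Y$ fixes all its neighbours. The same holds if $\epsilon(\tau)=1$ and $\tau\notin Y$, since then $\tau$ has no neighbour in $Y$. If $\epsilon(\tau)=1$ and $\tau\in Y$, then $Y$ contains every neighbour of $\tau$ except the one over $(1,0)$. As $s$ is trivial on $\Omega_1$, the permutation induced at $(y,\tau)$ is then $s$. Hence $s_Y\in G$.

The elements $s_Y$ are non-trivial and have disjoint supports, and there are at least $D/b$ of them. Therefore
$$|G_{uv}|=\frac{|G|}{dn}\ge\frac{2^{n/(2db)}}{dn}.$$
Since $D$ can be arbitrarily large, the theorem follows.
\end{proof}

\section{Groups that are not semiprimitive}\label{sec:lower}

\begin{theorem}\label{thm:lower}
Let $L$ be a transitive group with a normal subgroup $K$ that has $k\ge2$ orbits and is not semiregular. Then there are locally-$L$ pairs of arbitrarily large order $n$ with $|G_{uv}|\ge n^\alpha$, where $\alpha=1/\log_2(|L|\,(k+1)!)$.
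\end{theorem}

The stabilisers that we use are similar to those in the proof of~\cite[Theorem~4]{PSVRes}, where the graph is obtained from residual finiteness and its order is not controlled. To keep the graph small, we work inside an iterated wreath product, using a recursion of the kind that defines Grigorchuk's group~\cite{Grigorchuk}.

Let $H=L_\omega$ be a point-stabiliser, let $\bar L=L/K$ and let $\bar H=HK/K$. The group $\bar L$ acts transitively on the set $\Delta$ of $K$-orbits, and $\bar H$ is the stabiliser of a point $\beta\in\Delta$. If $P\le\Sym(J)$, then an element $g$ of a wreath product $X\wr P$ consists of a permutation of $J$ and \emph{components} $g_j\in X$, with $(gh)_j=g_jh_{j^g}$. We regard $P$ as the subgroup of elements with trivial components.

\begin{lemma}\label{lem:recursion}
For every $m\ge0$ there are a set $J$ of size $(k+1)^m$, a point $o\in J$, a group $P\le\Sym(J)$ of order at most $((k+1)!)^{|J|-1}$, a homomorphism $\phi\colon\bar L\to\bar L\wr P$ and an element $t\in P$ such that
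\begin{itemize}
\item[(a)] for $l\in\bar L$, the element $\phi(l)$ fixes $o$, has component $l$ at $o$, and has all other components in $\bar H$;
\item[(b)] $t^2=1$ and $t$ centralises $\phi(\bar H)$, and $t$ moves $o$ if $m\ge1$;
\item[(c)] $\la\phi(\bar L),t\ra$ is transitive on $J$.
\end{itemize}
\end{lemma}

\begin{proof}
For $m=0$, take $J=\{o\}$, $\phi(l)=l$ and $t=1$. Given the objects for $m$, put
$$\Delta^*=\Delta\cup\{\infty\},\quad J^*=J\times\Delta^*,\quad o^*=(o,\infty),\quad P^*=P\wr\Sym(\Delta^*).$$
Then $|P^*|=|P|^{k+1}(k+1)!$ satisfies the required bound. We identify $\bar L\wr P^*$ with $(\bar L\wr P)\wr\Sym(\Delta^*)$, and describe elements by their components over $\Delta^*$.

For $\gamma\in\Delta$, choose $r_\gamma\in\bar L$ taking $\beta$ to $\gamma$, with $r_\beta=1$. Note that $r_\gamma lr_{\gamma^l}^{-1}\in\bar H$ for all $l\in\bar L$. Let $\phi^*(l)$ act on $\Delta$ as $l$ does and fix $\infty$, with components
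$$\phi^*(l)_\infty=\phi(l),\qquad\phi^*(l)_\gamma=\phi(r_\gamma lr_{\gamma^l}^{-1})\quad(\gamma\in\Delta).$$
This defines a homomorphism. It satisfies (a), because all components of an element of $\phi(\bar H)$ lie in $\bar H$.

Let $t^*\in P^*$ act on $\Delta^*$ as the transposition $(\infty\ \beta)$, with trivial components at $\infty$ and $\beta$, and with component $t$ at every other point. It is an involution and moves $o^*$. For $h\in\bar H$, the element $\phi^*(h)$ fixes $\infty$ and $\beta$ and has component $\phi(h)$ at both, while its other components commute with $t$. So it commutes with $t^*$, which proves (b).

The group $Q=\la\phi^*(\bar L),t^*\ra$ is transitive on $\Delta^*$. Choose $\gamma\in\Delta\setminus\{\beta\}$. The element $g=\phi^*(r_\gamma)^{-1}t^*$ takes $\gamma$ to $\infty$ and has trivial component at $\gamma$. Hence $g^{-1}t^*g$ fixes $\infty$ and has component $t$ there. The components at $\infty$ of the elements of $Q$ fixing $\infty$ therefore include all of $\la\phi(\bar L),t\ra$, and (c) follows.
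\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Apply Lemma~\ref{lem:recursion} with $m\ge1$. Let $A$ consist of those $g\in L\wr P$ whose image in $\bar L\wr P$ lies in $\phi(\bar L)$ and which satisfy $g_j\in H$ for all $j\ne o$. By (a), $A$ is a subgroup fixing $o$, and the map $\rho\colon g\mapsto g_o$ is a homomorphism from $A$ onto $L$.

Let $C=\rho^{-1}(H)$. This group consists of the elements of $H\wr P$ whose image in $\bar L\wr P$ lies in $\phi(\bar H)$, so it is normalised by $t$. Since $t$ moves $o$, we have $t\notin A$, and every element of $A^t$ has its component at $o$ in $H$. Hence $A\cap A^t=C$.

Let $G=\la A,t\ra$, and let $\Gamma$ be the coset graph with vertices $Ag$ and edges $\{Ag,Atg\}$, for $g\in G$. It is connected and $G$ acts transitively on its arcs. The stabiliser $A$ acts on the neighbours of the vertex $A$ as it does on the cosets of $C$, that is, as $L$ via $\rho$.

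The kernel $R$ of $G$ on $\Gamma$ lies in $\ker\rho$, so its elements fix $o$ and have trivial component there. As $R\norml G$ and $G$ is transitive on $J$ by (c), the same holds at every point of $J$. So $R=1$, and $(\Gamma,G)$ is locally-$L$.

The arc-stabiliser $C$ contains $(K\cap H)^J$, and $K\cap H\ne1$. Thus $|C|\ge2^{|J|}$, whereas $n\le|L\wr P|\le(|L|\,(k+1)!)^{|J|}$. Hence $|C|\ge n^\alpha$. Finally, $|C|\to\infty$ as $m\to\infty$, and therefore $n\to\infty$.
\end{proof}

\section{Proof of the main theorem and examples}\label{sec:end}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Every locally-$L$ pair satisfies $|G_{uv}|\le|L_\omega|^{(n-2)/2}$ by~\cite[Theorem~5]{PSV}. So, by Theorem~\ref{thm:exp}, a group that is not orbit-faithful has graph-type $\Exp$. An orbit-faithful group that is not semiprimitive has graph-type $\Pol$ by Theorems~\ref{thm:poly} and~\ref{thm:lower}.

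Let $L$ be semiprimitive. Let $f(n)$ be the largest order of an arc-stabiliser in a locally-$L$ pair of order $n$, with $f(n)=1$ if there is no such pair. Theorem~\ref{thm:semi} gives $\log f(n)/\log n\to0$. Hence $L$ has graph-type $\Cons$ if $f$ is bounded, and $\Sub$ otherwise.

Every transitive group falls under exactly one of these three cases, so the converse implications hold as well.
\end{proof}

A transitive group with an abelian normal subgroup that is not semiregular is not orbit-faithful, and so has graph-type $\Exp$. This applies to the three groups of degree $6$ treated in~\cite{HPV}, and to $\mathrm{AGL}_2(q)$ acting on the lines of the affine plane. By contrast, for $m\ge5$, the group $\Sym(m)\times\Sym(2)$ in its product action on $2m$ points is orbit-faithful and not semiprimitive, so it has graph-type $\Pol$.

Semiprimitive groups of degree at most $8$ have graph-type $\Cons$ by~\cite[Section~3]{PSVRes}. We therefore have a complete answer in these degrees, covering in particular the four groups of degree $8$ listed as unknown in~\cite[Table~1]{MV}.

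\begin{corollary}
A transitive permutation group of degree at most $8$ has graph-type $\Cons$ if it is semiprimitive, $\Exp$ if it is not orbit-faithful, and $\Pol$ otherwise.
\end{corollary}

The same statement holds in every degree if and only if the conjecture of~\cite{PSVRes} is true.

\end{document}
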